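\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\bf Lower Bounds for Proximal MCMC\\ in Constrained and Regularized Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Proximal Markov chain Monte Carlo (ProxMCMC) accesses a regularizer or a constraint through its proximal map. This is a powerful oracle. Each call solves a convex program exactly, and polylogarithmically many calls suffice to sample any Gaussian, so the known lower bounds for gradient-based sampling do not apply to it. We prove that every algorithm needs $\Omega(\min\{\sqrt\kappa/\log\kappa,\sqrt d\})$ proximal evaluations to sample a strongly log-concave posterior with condition number $\kappa$ in dimension $d$. For $\kappa\le d$ this is the known gradient lower bound, up to logarithms. We also prove that sampling from a convex body needs $\Omega(\sqrt d)$ Euclidean projections. Both bounds hold for exact oracles, arbitrary adaptive envelope parameters, constant total-variation error and a warm start. The proofs hide a random matrix in a normalizing constant, which minimization does not see, and extend the Wishart method to matrix--vector queries that are defined by fixed-point equations.
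\end{abstract}

\newpage

\section{Introduction}

Bayesian inference for a regularized or constrained model calls for samples from a density
$$
\pi(\theta)\propto\exp\{-f(\theta)-g(\theta)\},\qquad\theta\in\R^d,
$$
where $f$ is a negative log-likelihood and $g$ is a convex penalty or the indicator of a convex set. Proximal MCMC replaces $g$ by its Moreau--Yosida envelope $g^\lambda$, whose gradient costs one proximal evaluation \citep{pereyra,durmus}. \citet{source} developed this idea into a general framework based on projections and Hamiltonian Monte Carlo. They observed that a small $\lambda$ improves accuracy but slows mixing, and they left this trade-off open. Behind it lies a question that does not depend on any particular sampler: if we can optimize against $g$ at unit cost, how much does it cost to sample?

Work on this question has concentrated on upper bounds. Examples are the analyses of projected and proximal Langevin algorithms by \citet{bubeck}, \citet{brosse} and \citet{xin}, and the constrained samplers of \citet{dang}. Their costs grow polynomially with the dimension or with the smoothness of the envelope. Another line of work assumes a \emph{restricted Gaussian oracle}, which samples exactly from a Gaussian multiplied by $e^{-g}$ \citep{lee,liuchewi}. It is natural to hope that this oracle can be built from a few proximal maps, or that varying $\lambda$ over many scales removes the effect of ill-conditioning.

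The available lower bounds do not exclude these hopes. For gradient queries, \citet{chewi} and \citet{zhoua} proved bounds of order $\min\{\sqrt\kappa,d\}$, up to logarithms, using Gaussian targets. But the proximal map of a quadratic is a resolvent, so rational approximation of the inverse square root \citep{hale} samples a Gaussian with $O(\log\kappa\log d)$ proximal calls. For bounded $\kappa$, gradient complexity is superpolylogarithmic in $d$ \citep{zhoub} but subpolynomial \citep{openai}. The recent bounds for convex bodies concern membership queries \citep{vempala,liupeng}. In optimization, \citet{woodworth} proved proximal lower bounds by splitting the objective into terms with separate oracles. No such splitting is available when the proximal map of the entire potential is given. We are not aware of a published lower bound for sampling in this model.

In this paper we prove two such bounds. Smooth strongly log-concave posteriors require
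$$
\Omega\big(\min\{\sqrt\kappa/\log\kappa,\ \sqrt d\}\big)
$$
proximal evaluations (Theorem~\ref{thm:smooth}). Uniform and Gaussian distributions on convex bodies require $\Omega(\sqrt d)$ projections (Theorem~\ref{thm:body}). These results have three consequences. First, for $\kappa\le d$ the square-root barrier in the condition number survives the passage from gradients to proximal maps. No choice of sampler or schedule for $\lambda$ avoids it, even from a warm start. Second, Gaussian targets are exponentially easier than general log-concave targets for proximal methods. Third, a single call to the restricted Gaussian oracle can cost $\Omega(\sqrt d)$ proximal calls, so the two oracles are polynomially separated.

The rest of the paper is arranged as follows. Section~2 fixes the oracle model. Section~3 explains the mechanism on a hierarchical Gaussian model, and Section~4 turns it into a general method. Section~5 applies the method to regularized and constrained estimation and states the two theorems. Section~6 discusses what remains open. Complete proofs are in the supplementary material.

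\section{Background}

We write $|\cdot|$ for the Euclidean norm and $\mathbb B$ for its unit ball. The operator, Frobenius and nuclear norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$. Singular values are listed in \emph{increasing} order, $\sigma_1\le\sigma_2\le\cdots$. Unnumbered constants $c,C$ are positive and absolute, and may change from line to line.

\subsection{Moreau--Yosida Envelopes and Proximal Maps}

For a proper closed convex function $g$ and $\lambda>0$, put
$$
g^\lambda(\theta_0)=\min_\theta\Big\{g(\theta)+\frac{|\theta-\theta_0|^2}{2\lambda}\Big\},
$$
and let $\prox_g^\lambda(\theta_0)$ be the minimizer. Then $\nabla g^\lambda(\theta_0)=\{\theta_0-\prox_g^\lambda(\theta_0)\}/\lambda$. If $g$ is the convex indicator of a set $\mathcal E$, the proximal map is the Euclidean projection onto $\mathcal E$ for every $\lambda$. If $f=|\theta|^2/2$, then
$$
\prox_{f+g}^\lambda(\theta_0)=\prox_g^{\lambda/(1+\lambda)}\big(\theta_0/(1+\lambda)\big),
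$$
so access to $g$ includes access to the proximal map of the whole potential.

\subsection{The Oracle Model}

The function $f$ is known. A \emph{query} specifies $\theta_0\in\R^d$ and $\lambda>0$, and receives the exact point $\prox_g^\lambda(\theta_0)$ together with the value of $g$ there. When $g$ is smooth, a query may instead ask for $g(\theta_0)$ and $\nabla g(\theta_0)$. Algorithms are adaptive and randomized, and may perform arbitrary Borel computations between queries.

\begin{definition}
A law $\mu$ is \emph{$\omega$-warm} for $\pi$ if $\mu\le\omega\pi$. An \emph{$\omega$-sampler of cost $T$} for a class of targets is an algorithm with the following property. For every $\pi$ in the class and every $\omega$-warm $\mu$, given one draw from $\mu$, it makes at most $T$ queries in expectation and outputs a point whose law is within total-variation distance $1/4$ of $\pi$.
\end{definition}

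The law $\mu$ is not disclosed. An algorithm may ignore the initial draw, so our lower bounds also apply to cold starts.

\section{An illustrative case study}

This section is motivation only. Let $x\in\R^m$ and $y\in\R^n$. Let $M(u)$ be a symmetric $n\times n$ matrix that depends linearly on $u\in\R^m$, and let $A$ be an unknown $m\times m$ matrix. For small $u=Ax$, consider the potential
$$
\tfrac12|x|^2+\varphi(Ax,y/\varepsilon),\qquad
\varphi(u,y)=\tfrac12y^T\{I+M(u)\}^{-1}y.
$$
It is jointly convex. Eliminating $y$ by minimization, after any linear tilt, gives
$$
\min_y\{\varphi(u,y)-v\cdot y\}=-\tfrac12|v|^2-\tfrac12v^TM(u)v,
$$
which is \emph{affine} in $u$. Eliminating $y$ by integration gives, when $\tr M(u)=0$,
$$
-\log\int e^{-\varphi(u,y)}\,dy=\text{const}-\tfrac12\log\det\{I+M(u)\}\approx\text{const}+\tfrac14\|M(u)\|_F^2,
$$
which is \emph{quadratic} in $u$.

We can arrange that $\|M(u)\|\le|u|$ while $\|M(u)\|_F^2$ is of order $n|u|^2$. The marginal of $x$ is then nearly Gaussian, with precision $I+\beta A^TA$ and $\beta\asymp n$. If $A$ has independent $N(0,1/m)$ entries, then $\sigma_1(A)$ is typically of order $1/m$. Once $n\asymp m^2$, the size of a sample therefore reveals whether $\sigma_1(A)$ is unusually small.

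A proximal map sees little of this curvature when $\varepsilon$ is small. A step long enough to move $x$ amounts to a full minimization over $y$. A step short enough to hold $y$ in place barely moves $x$. In either case the answer carries about one product with $A$ and one with $A^T$. Learning about $\sigma_1(A)$ takes order $m\asymp\sqrt d$ such products.

The difficulty is that the multiplied vectors solve an equation involving $A$. They are not chosen before the answer is seen, so the usual Gaussian conditioning is invalid. Approximating the answer by an iteration does not help, since an algorithm may exploit the exact digits of the remainder.

\section{Methodology}

The general argument has three steps.

\textbf{1. Implicit queries.} Let $\Omega=\{A\in\R^{m\times m}:\|A\|<4\}$, and give $A$ the prior density
$$
\varpi(A)\propto\exp(-m\|A\|_F^2/2)\,\chi(A),\qquad\chi(A)=\min\{1,(4-\|A\|)_+\}.
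$$
For $\xi=(s,w)\in\R^m\times\R^m$ write $\widehat A\xi=(A^Tw,As)$.

\begin{definition}
A \emph{$\delta$-query} is a map $\xi:\Omega\to\R^{2m}$ such that, for all $A,A'\in\Omega$,
\begin{equation}\label{eq:query}
|\xi(A)-\xi(A')|\le\delta\,|\widehat A\xi(A)-\widehat{A'}\xi(A')|.
\end{equation}
Its \emph{answer} is the pair $(\xi(A),\widehat A\xi(A))$.
\end{definition}

Ordinary matrix--vector products are the case of constant $\xi$. We use primes for quantities evaluated at $A'$. If
\begin{equation}\label{eq:balance}
|s-s'|\le\delta_1|A^Tw-A'^Tw'|,\qquad|w-w'|\le\delta_2|As-A's'|,
\end{equation}
then multiplying $w$ by $\sqrt{\delta_1/\delta_2}$ produces a $\sqrt{\delta_1\delta_2}$-query.

\begin{proposition}\label{prop:implicit}
There are absolute constants $c_0,c_1>0$ such that the following holds for all large $m$. Let $A\sim\varpi$, and let an algorithm make at most $m/8$ adaptive $\delta$-queries with $\delta=c_0/\log m$. Let $E$ be an event determined by its random seed and the answers, with $\Prob(E)\ge1-c_1$. Then
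$$
\Prob\big(E,\ \sigma_1(A)\le\eta/m\big)\ge c_1\eta\qquad\text{for all }0<\eta\le1.
$$
\end{proposition}

\textbf{2. From sampling to singular values.} Given $K$ and $\beta\in[Km^2,2Km^2]$, put
$$
H_A=I+\beta A^TA,\qquad\mathcal D_A=\{x:|x|\le1,\ \beta|Ax|^2\le500m\}.
$$
Consider targets $(\pi_A)_{A\in\Omega}$ whose first $m$ coordinates are called $x$, and which satisfy three conditions.
\begin{itemize}
\item[(H1)] Every oracle query can be answered from the answer to one $(c_0/\log m)$-query.
\item[(H2)] For $|x|\le1$, the conditional law of the other coordinates given $x$ depends on $A$ only through $Ax$.
\item[(H3)] The marginal density of $x$ is proportional to a function $F_A$ with $\int_{|x|>2}F_A\le e^{-m^2/4}$ and
$$
F_A(x)\le4e^{-x^TH_Ax/2}\ \text{ for }|x|\le2,\qquad F_A(x)\ge\tfrac1{100}e^{-x^TH_Ax/2}\ \text{ on }\mathcal D_A.
$$
\end{itemize}

\begin{proposition}\label{prop:reduction}
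There are absolute constants $K\ge10^6$, $\omega$ and $c$ such that, for all large $m$, every $\omega$-sampler for a family satisfying (H1)--(H3) has cost at least $cm$.
\end{proposition}

\textbf{3. Hiding the matrix.} We need a version of the function in Section~3 that is well behaved for all $y$. It is defined through its conjugate in $y$,
\begin{equation}\label{eq:phi}
\varphi(u,y)=\sup_{v\in\R^n}\big\{v\cdot y-\tfrac12|v|^2-u\cdot q(v)\big\},
\end{equation}
and is jointly convex as a supremum of affine functions.

\begin{lemma}\label{lem:phi}
There is an absolute $u_0\in(0,1/4]$ such that, for every large even $n\ge8m+4$, some smooth $q:\R^n\to\R^m$ has the following properties whenever $|u|\le u_0$.
\begin{enumerate}
\item[(1)] The map $q$ and its derivative vanish at $0$ and on $\{|v|\ge5\sqrt n\}$. Moreover $|q|\le Cn$, $\|Dq\|\le C\sqrt n$ and $\|\nabla^2(u\cdot q)\|\le1/2$.
\item[(2)] We have $|y|^2/3\le\varphi(u,y)\le|y|^2$, and $\varphi(u,y)=|y|^2/2$ for $|y|\ge5\sqrt n$.
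\item[(3)] Let $\nu(t)=e^{-t}$, or let $\nu(t)=(1-t/b)_+^b$ with $b\ge13n$. The ratio
$$
\mathcal I(u)=\int\nu(\varphi(u,y))\,dy\Big/\int\nu(|y|^2/2)\,dy
$$
satisfies $\frac12e^{-n(|u|^2+|u|^4)/576}\le\mathcal I(u)\le2e^{-n|u|^2/576}$.
\end{enumerate}
\end{lemma}

From now on we put $\gamma=u_0/13$ and $\beta=n\gamma^2/288$, and choose the even integer $n$ so that $\beta\in[Km^2,2Km^2]$. Thus $n\asymp m^2$.

\vspace{0.3cm}
\noindent\textbf{Remark:} For explicit queries, Proposition~\ref{prop:implicit} is a form of the Wishart argument of \citet{braverman}. \citet{chewi} brought that argument to sampling through the norm of a sample, and we use the same test. Two-sided matrix--vector bounds appear in \citet{derezinski} and \citet{wu}. In the Wishart argument the unexplored block is exactly Gaussian. Here each query tilts its law by a Jacobian, as in the Kac--Rice formula. We bound this tilt, and then use the standard loop equation of random matrix theory to show that it cannot open a gap at the bottom of the spectrum.

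\section{Examples}

\subsection{Regularized estimation}

Let $\mathcal P(d,\kappa)$ consist of the targets with $f(\theta)=|\theta|^2/2$ and $g$ smooth, minimized at the origin, and satisfying $0\preceq\nabla^2g\preceq(\kappa-1)I$. Up to scaling, these are the smooth strongly log-concave densities with condition number at most $\kappa$ and known mode.

\begin{theorem}\label{thm:smooth}
There are absolute constants $c,\omega,d_0$ such that, for all $d,\kappa\ge d_0$, every $\omega$-sampler for $\mathcal P(d,\kappa)$ has cost at least
$$
c\min\Big\{\frac{\sqrt\kappa}{\log\kappa},\ \sqrt d\Big\}.
$$
\end{theorem}

Up to a rescaling by $\sqrt2$, the hard potentials are
\begin{equation}\label{eq:smooth}
U_A(x,y,z)=\tfrac12|x|^2+\Lambda p(x)+\varphi\big(\gamma A\varrho(x),y/\varepsilon\big)+\tfrac12|z|^2.
\end{equation}
Here $\varrho$ is a cutoff of the identity map, $p$ is a known penalty that vanishes on $\mathbb B$, and $z\in\R^{d-m-n}$ fills out the dimension. We take $\Lambda\asymp n$ and $\varepsilon\asymp1/(\sqrt n\log m)$.

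\subsection{Constrained estimation}

\begin{theorem}\label{thm:body}
Fix $f=0$ or $f(\theta)=|\theta|^2/2$. Consider the targets $\pi\propto e^{-f}$ on convex bodies $\mathcal E$ with $2d^{-2}\mathbb B\subseteq\mathcal E\subseteq2\mathbb B$, accessed through exact Euclidean projection. There are absolute constants $c,\omega,d_0$ such that, for $d\ge d_0$, every $\omega$-sampler for this class has cost at least $c\sqrt d$.
\end{theorem}

With $b=d-m-n$ and $\varepsilon=2d^{-2}$, the hard bodies are
\begin{equation}\label{eq:body}
\mathcal E_A=\big\{(x,y,z)\in\R^m\times\R^n\times\R^b:\ |x|\le1,\ \varphi(\gamma Ax,y/\varepsilon)+|z|/\varepsilon\le b\big\}.
\end{equation}
For $f=|\theta|^2/2$, a draw from $\pi$ is precisely one call to the restricted Gaussian oracle of $\mathcal E$. This gives the separation of oracles stated in the introduction.

\section{Discussion}

The theorems locate a cost of ProxMCMC that tuning cannot remove. A posterior depends on the volumes of the fibers of its potential, whereas a proximal map reports only minimizers. The bounds are worst-case statements. They do not say that a specific penalty, such as the $\ell_1$-norm, is hard.

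We have not determined the proximal complexity completely. From a warm start, $\widetilde O(\sqrt\kappa\,d^{1/4})$ gradient queries suffice \citep{bps}, which differs from Theorem~\ref{thm:smooth} by a factor $d^{1/4}$, up to logarithms, when $\kappa\le d$. Our lower bound stops growing at $\sqrt d$, because hiding an $m\times m$ matrix uses order $m^2$ coordinates. We do not know whether $\sqrt d$ is the true order for arbitrarily ill-conditioned targets, up to logarithmic factors in $d$ and $\kappa$.

Finally, the hard targets are far from isotropic, and the proof uses the fact that proximal maps are taken in the Euclidean metric. Isotropic targets and variable-metric proximal maps are natural next cases.

\clearpage
\section*{Supplementary Material}
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{S.\arabic{section}}
\renewcommand{\theequation}{S.\arabic{equation}}

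\section{Theoretical properties of implicit queries}

Throughout, $m$ is larger than a suitable absolute constant. We use two facts about a $k\times l$ matrix $G$ with independent standard normal entries and $k\le l$. First, each of the inequalities $\|G\|\le\sqrt l+\sqrt k+t$ and $\sigma_1(G)\ge\sqrt l-\sqrt k-t$ fails with probability at most $e^{-t^2/2}$ \citep{davidson}. Second, if $k\ge2$ and $j=l-k+1$, then
$$
\Prob\{\sigma_1(G)\le1/t\}\le\big(e\sqrt l/(jt)\big)^j
$$
\citetext{\citealp{dongarra}; see \citealp[Proposition A.3]{halko}}.

By the first fact, $\varpi$ is at most twice the density of a matrix with independent $N(0,1/m)$ entries. Delete $j-1$ rows and apply interlacing and the second fact. Under $\varpi$ this gives
$$
\Prob\{m\sigma_j(A)\le j/t\}\le2(e/t)^j,\qquad1\le j<m.
$$
Put $Z_j=\min\{1,(m\sigma_j(A))^{-2}\}$ and $Y=\sum_{j\ge2}(m\sigma_j(A))^{-2}$. Integrating the tails, and using $\sigma_m\ge\sigma_{m-1}$ for $j=m$, we obtain
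\begin{equation}\label{eq:tails}
\Prob\{\sigma_1(A)\le t/m\}\le6t,\qquad\|Z_j\|_{L^4}\le Cj^{-2},\qquad\E Y^{3/4}\le C\sum_jj^{-3/2}\le C.
\end{equation}

For subspaces $\mathcal S,\mathcal W\subseteq\R^m$, let $\mathbb V(\mathcal S,\mathcal W)=\{\Delta:\Delta\mathcal S=0,\ \Delta^T\mathcal W=0\}$. A \emph{slice} is a nonempty set $\Gamma=\Omega\cap(A_0+\mathbb V(\mathcal S,\mathcal W))$. Call a law on $\Gamma$ \emph{$L$-regular} if its density with respect to Lebesgue measure on $\Gamma$ is proportional to $\varpi e^\Phi$, where $|\Phi(A)-\Phi(A')|\le L\|A-A'\|_*$. Conditioning on an explicit matrix--vector product restricts the density to a smaller slice, and so preserves $L$-regularity.

\begin{lemma}\label{lem:step}
Let $\delta\le1/32$, and let $A$ have an $L$-regular law on a slice with directions $\mathbb V(\mathcal S,\mathcal W)$. Given the answer to a $\delta$-query $\xi=(s,w)$, the law of $A$ is almost surely $(L+8\delta)$-regular on a slice with directions $\mathbb V(\mathcal S+\R s,\mathcal W+\R w)$.
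\end{lemma}

\begin{proof}
(Level sets) Since $\|\widehat{A'}\|<4$, inequality \eqref{eq:query} implies
\begin{equation}\label{eq:sens}
|\xi(A')-\xi(A)|\le2\delta\,|(\widehat{A'}-\widehat A)\xi(A)|.
\end{equation}
Hence $\xi$ is locally Lipschitz. Also, $A'$ has the same answer as $A$ exactly when $(\widehat{A'}-\widehat A)\xi(A)=0$. The level sets of the answer in the given slice $\Gamma$ are therefore the claimed slices.

It suffices to show that the conditional laws of \emph{Lebesgue} measure on $\Gamma$ have log-densities that are $8\delta$-Lipschitz in the nuclear norm. The lemma then follows on multiplying by $\varpi e^\Phi$.

(A shift that preserves the answer) Write $\mathbb V=\mathbb V(\mathcal S,\mathcal W)$ and fix $\Delta_0\in\mathbb V$. Let $\Delta(\xi)$ be the orthogonal projection of $\Delta_0$ onto $\mathbb V(\mathcal S+\R s,\mathcal W+\R w)$. Then
\begin{equation}\label{eq:annihilate}
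\widehat{\Delta(\xi)}\,\xi=0.
\end{equation}
Divide $\R^{2m}$ into four strata according to whether $s\in\mathcal S$ and whether $w\in\mathcal W$. On each stratum, $\Delta$ is the restriction of a smooth $\mathbb V$-valued map defined on an open neighborhood. Fix a stratum, and use this smooth map when differentiating.

Put $\Psi(A)=A+\Delta(\xi(A))$. Let $\Gamma_0$ be the set of $A\in\Gamma$ for which $\xi(A)$ lies in the stratum and $\Psi(A)\in\Gamma$. On $\Gamma_0$ the map $\Psi$ preserves the answer, so it is injective.

(Its Jacobian) Almost every $A\in\Gamma_0$ is a density point of $\Gamma_0$ at which $\xi|_\Gamma$ is differentiable. Fix such a point, and let $\mathcal T\subseteq\R^{2m}$ be the range of $D\xi$. By \eqref{eq:sens}, $|D\xi[V]|\le2\delta|\widehat V\xi|$ for $V\in\mathbb V$. So there is a linear map $Q:\R^{2m}\to\mathcal T$ with $\|Q\|\le2\delta$ and $D\xi[V]=Q\widehat V\xi$.

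Differentiating \eqref{eq:annihilate} at the density point gives $\widehat{D\Delta[t]}\,\xi=-\widehat\Delta t$ for $t\in\mathcal T$. Hence $D\xi\circ D\Delta=-Q\widehat\Delta$ on $\mathcal T$. Sylvester's determinant identity yields
$$
\det D\Psi=\det(I_{\mathbb V}+D\Delta\circ D\xi)=\det(I_{\mathcal T}-Q\widehat\Delta|_{\mathcal T})=\det(I_{2m}-Q\widehat\Delta).
$$
Both $A$ and $A+\Delta$ lie in $\Omega$, so $\|Q\widehat\Delta\|\le16\delta\le1/2$. Since $\|\widehat\Delta\|_*=2\|\Delta\|_*$, we conclude that
$$
|\log\det D\Psi|\le2\|Q\widehat\Delta\|_*\le8\delta\|\Delta\|_*.
$$

(Disintegration) Let $h\ge0$ be continuous with compact support in $\Omega$. Let $\Gamma_1\subseteq\Gamma$ be the preimage of any Borel set of answers within the stratum. The area formula for injective locally Lipschitz maps gives
$$
\int_{\Gamma_1}h\big(A+\Delta(\xi(A))\big)\,e^{-8\delta\|\Delta(\xi(A))\|_*}\,dA\le\int_{\Gamma_1}h(A)\,dA.
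$$
Thus, for almost every answer, the conditional law $\mu$ satisfies
\begin{equation}\label{eq:shift}
\int h(A+\Delta)\,d\mu(A)\le e^{8\delta\|\Delta\|_*}\int h\,d\mu
\end{equation}
with $\Delta=\Delta(\xi)$. Let $h$ and $\Delta_0$ run through countable dense families. By continuity, \eqref{eq:shift} holds simultaneously for all $h$ and all directions $\Delta$ of the new slice.

Taking $h$ to be translates of a mollifier shows that the mollifications of $\mu$ have $8\delta$-Lipschitz logarithms on compact subsets of the slice. By the Arzel\`a--Ascoli theorem, $\mu$ has a density with the same property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:implicit}]
(Reduction to a square block) Condition on the seed and all answers. By Lemma~\ref{lem:step} and induction, $A$ is $L$-regular with $L=\delta m$, on a slice with $\dim\mathcal S,\dim\mathcal W\le m/8$. Write $P_{\mathcal V}$ for the orthogonal projection onto a subspace $\mathcal V$.

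The space $\mathcal L=(\mathcal W+A\mathcal S)^\perp$ is known and has dimension $N\ge3m/4$. Reveal $P_{\mathcal L^\perp}A$. Almost surely $A$ is invertible, so the kernel of this matrix is $\mathcal R_0=A^{-1}\mathcal L$. This kernel has dimension $N$ and meets $\mathcal S$ only at $0$. Hence $\mathcal R=P_{\mathcal S^\perp}\mathcal R_0$ is a known $N$-dimensional subspace of $\mathcal S^\perp$. Reveal $AP_{\mathcal R^\perp}$ as well.

The only unknown part of $A$ is now the $N\times N$ block $B=P_{\mathcal L}A|_{\mathcal R}$. The additional products were explicit, so its conditional density is proportional to
\begin{equation}\label{eq:block}
\exp\{-m\|B\|_F^2/2+\Phi(B)\}\,\chi(A),
\end{equation}
with $\Phi$ still $L$-Lipschitz in the nuclear norm. For $r\in\mathcal R_0$ we have $Ar=BP_{\mathcal S^\perp}r$ and $|r|\ge|P_{\mathcal S^\perp}r|$. The min--max principle gives
\begin{equation}\label{eq:interlace}
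\sigma_j(A)\le\sigma_j(B),\qquad j\le N.
\end{equation}

(The block has a small singular value) Define
$$
R=(B^TB+m^{-2}I)^{-1},\qquad X=BR,\qquad Z=m^{-2}\tr R=\sum_{j\le N}\frac1{1+m^2\sigma_j(B)^2}.
$$
From $dX=(dB)R-BR\{(dB)^TB+B^TdB\}R$ we compute
\begin{align*}
\operatorname{div}X&=N\tr R-\tr(B^TBR^2)-\tr(BRB^T)\tr R\\
&=m^2Z^2-\tr R+m^{-2}\tr R^2\ \le\ m^2Z^2.
\end{align*}
Also $\langle B,X\rangle=N-Z$ and $\|X\|\le m/2$. By \eqref{eq:interlace}, $Z\le\sum_jZ_j$ and $\|X\|_*\le m\sum_jZ_j^{1/2}$. So \eqref{eq:tails} gives $\|Z\|_{L^4}\le C$ and $\E\|X\|_*\le Cm\log m$. These are unconditional expectations.

The density \eqref{eq:block} is Lipschitz with compact support. Integrate by parts against $X$, and then average over the conditioning:
$$
m^2\E Z^2\ge m\E(N-Z)-L\,\E\|X\|_*-\frac m2\,\E\frac{\mathbf 1\{\|A\|\ge3\}}{\chi(A)}.
$$
The last expectation is at most $2e^{-m/2}$, since $\chi$ cancels against the prior. Hence $\E Z^2\ge3/4-Cc_0-O(1/m)\ge1/2$ if $c_0$ is small enough.

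Let $C_1\ge1$. On the event $\sigma_1(B)>C_1/m$ we have $Z\le\sum_j\min\{C_1^{-2},Z_j\}$, and the right side has $L^2$ norm at most $C/C_1$. Fix $C_1$ so that this is at most $1/2$. Then $\E[Z^2;\,\sigma_1(B)\le C_1/m]\ge1/4$. The Cauchy--Schwarz inequality gives $\Prob\{\sigma_1(B)\le C_1/m\}\ge3c'$ for an absolute $c'>0$. Therefore, if $\Prob(E)\ge1-c'$ and $m$ is large,
\begin{equation}\label{eq:edge}
\Prob\big(E,\ \sigma_1(B)\le C_1/m,\ \|A\|\le5/2\big)\ge c'.
\end{equation}

(Shrinking that singular value) In singular value coordinates, Lebesgue measure on square matrices has Jacobian proportional to $\prod_{i<j}(\sigma_j^2-\sigma_i^2)$. Condition further on the singular vectors of $B$ and on $\sigma_2(B),\dots,\sigma_N(B)$. The density of $t=\sigma_1(B)$ on $(0,\sigma_2(B))$ is then proportional to
$$
\prod_{j\ge2}\{\sigma_j(B)^2-t^2\}\;e^{-mt^2/2+\Phi}\,\chi(A).
$$
On the event in \eqref{eq:edge}, replace $t$ by $\eta t/C_1$. This changes $A$ by at most $C_1/m$ in nuclear norm. The factor $\chi$ remains $1$, and $\Phi$ changes by at most $\delta C_1\le1$. The other factors increase, and $E$ is unaffected. Consequently
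$$
\Prob\big(E,\ \sigma_1(B)\le\eta/m\big)\ge\frac{c'\eta}{eC_1}.
$$
By \eqref{eq:interlace}, the proposition holds with $c_1=c'/(eC_1)$.
\end{proof}

\section{Details of the reduction from sampling}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Fix an odd integer $J$ with $e^{-J/50}\le c_1/12$. Using \eqref{eq:tails}, fix $C_2$ so that
$$
\sum_{j\ge1}(m\sigma_j(A))^{-2}\le C_2
$$
with probability at least $1-c_1/2$. Call such matrices \emph{stiff}. Call $A$ \emph{soft} if $\sigma_1(A)\le K^{-1/2}/m$, and \emph{tame} if $Y\le K/1000$. We take $K$ large in terms of $c_1$ and $C_2$. Then stiff matrices are tame, and
\begin{equation}\label{eq:types}
\Prob(\text{soft})\le6K^{-1/2},\qquad\Prob(\text{not tame})\le CK^{-3/4}.
\end{equation}

(Comparison with a Gaussian) Let $G_A=N(0,H_A^{-1})$, and suppose that $A$ is tame. The largest eigenvalue of $H_A^{-1}$ is at most $1$, and the others sum to at most $1/1000$. Also $\E_{G_A}\beta|Ax|^2\le m$. A standard normal lies in $[-1/2,1/2]$ with probability greater than $0.38$, so Markov's inequality gives $G_A(\mathcal D_A)\ge1/3$.

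The integral $I_A=\int e^{-x^TH_Ax/2}dx$ is at least $(1+16\beta)^{-m/2}$, which is much larger than $e^{-m^2/4}$. By (H3), $I_A/300\le\int F_A\le5I_A$. Thus the $x$-marginal $\rho_A$ of $\pi_A$ satisfies
\begin{equation}\label{eq:compare}
\rho_A\le1200\,G_A\text{ on }2\mathbb B,\qquad\rho_A\ge G_A/500\text{ on }\mathcal D_A,\qquad\rho_A(|x|>2)=o(1).
\end{equation}

Let $r=1/48000$. If $A$ is stiff, then $\tr H_A^{-1}\le C_2/K$, so $\rho_A(|x|\le r)\ge0.95$ for large $K$ and $m$. If $A$ is soft and tame, then $H_A$ has an eigenvalue at most $3$. In that case $G_A(|x|\le r)\le2r$, and $\rho_A(|x|\le r)\le0.05$.

(An inexpensive warm start) Let $k=\lfloor m/(32J)\rfloor$. For $t=17\sin^2\vartheta\in[0,17]$, consider the Fej\'er polynomial
$$
P(t)=\Big(\frac{\sin k\vartheta}{k\sin\vartheta}\Big)^2=1-\frac2{k^2}\sum_{i,j=1}^k\sin^2\{(i-j)\vartheta\}.
$$
It has degree $k-1$ in $t$, and $P(0)=1$. The two expressions give
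\begin{equation}\label{eq:fejer}
0\le P(t)\le\min\{1,17/(k^2t)\},\qquad c\min\{1,k^2t\}\le1-P(t)\le k^2t.
\end{equation}
For the lower bound on $1-P$, use the first expression when $k^2t\ge34$. Otherwise $k\vartheta\le\pi/\sqrt2$, and the second expression applies.

Let $h(t)=\{1-P(t)\}/t$, which is a polynomial. Draw independent standard normal vectors $g_1,g_2$, and put
$$
x_0=\beta^{-1/2}\,h(H_A/\beta)\,\big(A^Tg_1+\beta^{-1/2}g_2\big).
$$
Computing $x_0$ and $Ax_0$ takes at most $2k$ explicit queries. The vector $x_0$ is centered Gaussian with covariance
$$
\Sigma_0=\{I-P(H_A/\beta)\}^2H_A^{-1}\preceq H_A^{-1}.
$$
Suppose that $A$ is tame, and let $t_j=\sigma_j(A)^2+1/\beta$. By \eqref{eq:fejer}, $\tr\Sigma_0\le k^2/\beta+1/1000\le1/500$. Hence $\Prob(x_0\notin\mathcal D_A\mid A)\le1/250$.

The density of $x_0$ is at most $\prod_j\{1-P(t_j)\}^{-1}$ times that of $G_A$. We have
$$
1-P(t_j)\ge\frac c{J^2K},\qquad\sum_jP(t_j)\le1+\frac{17Ym^2}{k^2}\le CJ^2K.
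$$
Since $-\log(1-P)\le P/(1-P)$, the product is bounded in terms of $J$ and $K$ alone.

Replace $x_0$ by $0$ if it lies outside $\mathcal D_A$. Then draw the other coordinates from their conditional law under $\pi_A$, which is possible by (H2). By \eqref{eq:compare}, the result is within total-variation distance $1/250$ of an $\omega$-warm law, for an absolute $\omega$.

(The test) Suppose that an $\omega$-sampler has cost $T\le m/(320J)$. Stop it, with an arbitrary output, if it is about to exceed $20T$ queries. Run it $J$ times independently, each time from a fresh start constructed as above. By (H1), the whole experiment uses at most $2kJ+20TJ\le m/8$ of the queries allowed in Proposition~\ref{prop:implicit}.

For tame $A$, each output is within total-variation distance $1/4+1/20+1/250<0.31$ of $\pi_A$. Let $E$ be the event that most outputs satisfy $|x|\le r$. By Hoeffding's inequality, $\Prob(E\mid A)\ge1-e^{-J/50}$ for stiff $A$, and $\Prob(E\mid A)\le e^{-J/50}$ for soft and tame $A$. Thus $\Prob(E)\ge1-c_1$. On the other hand, \eqref{eq:types} gives
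$$
\Prob(E,\ \text{soft})\le CK^{-3/4}+6e^{-J/50}K^{-1/2}<c_1K^{-1/2}
$$
for large $K$. This contradicts Proposition~\ref{prop:implicit} with $\eta=K^{-1/2}$.
\end{proof}

\section{Details of the examples}

\begin{proof}[Proof of Lemma~\ref{lem:phi}]
(The matrices) We use the usual net argument for Euclidean sections \citep{figiel}. Let $k=n/2$ and $G(u)=k^{-1/2}\sum_iu_iG_i$, where the $G_i$ are independent $k\times k$ standard Gaussian matrices. On a $1/2$-net of the unit sphere with at most $5^m$ points, $\|G(u)\|\le3$ except with probability $5^me^{-k/2}<1/2$. On this event $\|G(u)\|\le6|u|$ for all $u$. The bound on the least singular value of an $m\times k^2$ Gaussian matrix also gives $\|G(u)\|_F\ge\sqrt k\,|u|/2$ for all $u$, with probability greater than $1/2$.

Fix a realization with both properties, and put
$$
M(u)=\frac16\begin{pmatrix}0&G(u)\\G(u)^T&0\end{pmatrix}.
$$
After precomposing with a linear contraction of $\R^m$, we have $\|M(u)\|\le|u|$ and $\|M(u)\|_F^2=n|u|^2/144$. The eigenvalues $\mu_i$ of $M(u)$ are symmetric about $0$. For $|u|\le1/4$ it follows that
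\begin{equation}\label{eq:logdet}
\frac{n|u|^2}{576}\le-\frac12\log\det\{I+M(u)\}=-\frac14\sum_i\log(1-\mu_i^2)\le\frac{n(|u|^2+|u|^4)}{576}.
\end{equation}

(The cutoff) Fix a smooth $\chi_0$ that equals $1$ on $[0,16]$ and $0$ on $[25,\infty)$. Define $q$ by
$$
u\cdot q(v)=\tfrac12v^TM(u)v\;\chi_0(|v|^2/n).
$$
This function of $v$, its gradient and its Hessian are bounded by $Cn|u|$, $C\sqrt n|u|$ and $C|u|$, respectively. This proves (1) for a small $u_0$.

The function $\varphi(u,\cdot)$ is the conjugate of $\frac12|v|^2+u\cdot q(v)$. The latter lies between $|v|^2/4$ and $3|v|^2/4$, and its Hessian lies between $I/2$ and $3I/2$. The maximizer in \eqref{eq:phi} is the unique solution of
\begin{equation}\label{eq:dual}
y=v+Dq(v)^Tu.
\end{equation}
For $|y|\ge5\sqrt n$ this solution is $v=y$, and (2) follows.

(The integral) For $|y|\le3\sqrt n$ the solution is $v=\{I+M(u)\}^{-1}y$, because this vector has norm at most $4\sqrt n$. So on that ball $\varphi$ equals $\varphi_0=\frac12y^T\{I+M(u)\}^{-1}y$. Everywhere, $\varphi$ and $\varphi_0$ are at least $|y|^2/3$, and $\nu(t)\le e^{-t}$. The Chernoff bound for a chi-squared variable gives
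$$
\Big|\int\nu(\varphi)\,dy-\int\nu(\varphi_0)\,dy\Big|\le\int_{|y|>3\sqrt n}e^{-|y|^2/3}dy\le(3\pi)^{n/2}(6e^{-5})^{n/2}.
$$
A linear substitution gives $\int\nu(\varphi_0)\,dy=\det\{I+M(u)\}^{1/2}\int\nu(|y|^2/2)\,dy$. The determinant is at least $(3/4)^n$. Since $\nu(t)\ge e^{-t-n/52}$ for $t\le n/2$, the last integral is at least $\frac12e^{-n/52}(2\pi)^{n/2}$. The relative error is therefore at most $2\cdot10^{-n/2}$, and (3) follows from \eqref{eq:logdet}.
\end{proof}

Both examples use the following consequence of the choice of $\beta$. If $u=\gamma Ax$, then $n|u|^2/576=\beta|Ax|^2/2$. If also $x\in\mathcal D_A$, then $n|u|^4/576\le125000/K\le1$. Hence
\begin{equation}\label{eq:I}
\mathcal I(\gamma Ax)\le2e^{-\beta|Ax|^2/2}\ \text{ for }|x|\le2,\qquad
\mathcal I(\gamma Ax)\ge\tfrac1{2e}e^{-\beta|Ax|^2/2}\ \text{ on }\mathcal D_A.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
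(Construction) Let $\varrho(x)=x\chi_1(|x|^2)$, where $\chi_1$ is smooth, takes values in $[0,1]$, equals $1$ on $[0,4]$ and vanishes on $[9,\infty)$. Then $|\varrho|\le3$, and the first two derivatives of $\varrho$ are bounded by $C$. In particular $|\gamma A\varrho(x)|<u_0$.

Let $p(x)=p_0(|x|)$, where $p_0(0)=p_0'(0)=0$ and $p_0''$ rises smoothly from $0$ on $[0,1]$ to $4$ on $[3/2,\infty)$. Then $0\preceq\nabla^2p\preceq4I$ everywhere. For $|x|\ge2$ we have $\nabla^2p\succeq I$ and $p\ge1/2$. Since $\varrho$ is linear on $2\mathbb B$, we may fix $\Lambda=Cn\ge m^2$ so that
\begin{equation}\label{eq:compensate}
\Lambda p(x)+\gamma\,a\cdot\varrho(x)\quad\text{is convex whenever }|a|\le4\sup|q|.
\end{equation}
Let $\varepsilon=c_2/(\sqrt n\log m)$ with a small absolute $c_2$, and let $\pi_A\propto e^{-U_A}$ with $U_A$ as in \eqref{eq:smooth}.

(Curvature) Put $u=\gamma A\varrho(x)$, and let $v$ solve \eqref{eq:dual} with $y/\varepsilon$ in place of $y$. The implicit function theorem shows that $\varphi$ is smooth, with gradient $(-q(v),v)$. Write $a=-A^Tq(v)$ and $\Theta=I+\nabla^2(u\cdot q)(v)$. The second derivative of $U_A$ in the direction $(h_x,h_y,h_z)$ is
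$$
|h_x|^2+\nabla^2(\Lambda p+\gamma a\cdot\varrho)[h_x,h_x]+(h_y/\varepsilon-e_x)^T\Theta^{-1}(h_y/\varepsilon-e_x)+|h_z|^2,
$$
where $e_x=\gamma Dq(v)^TA\,D\varrho(x)h_x$ and $a$ is held fixed in the second term. That term lies between $0$ and $Cn|h_x|^2$ by \eqref{eq:compensate}. For small $c_2$ we have $\varepsilon|e_x|\le|h_x|/2$. So the third term is at least
$$
|h_y-\varepsilon e_x|^2\ge|h_y|^2/2-|h_x|^2/4.
$$
Therefore $\frac12I\preceq\nabla^2U_A\preceq C\varepsilon^{-2}I$, and the minimizer of $U_A$ is the origin.

Take $f=|\theta|^2/4$ and $g=U_A-f$. Rescaling the coordinates by $\sqrt2$, which does not change the power of the oracle, places this target in $\mathcal P(d,Cn\log^2m)$.

(Queries) A proximal query to $g$ minimizes $U_A(\theta)+\tau|\theta|^2/2-\ell\cdot\theta$ for a known $\tau>-1/2$ and a known vector $\ell=(\ell_x,\ell_y,\ell_z)$. At the minimizer, put $s=\varrho(x)$ and $w=-q(v)$, so that $u=\gamma As$. The optimality conditions are $(1+\tau)z=\ell_z$ and
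\begin{align}
(1+\tau)x+\Lambda\nabla p(x)+\gamma D\varrho(x)^TA^Tw&=\ell_x,\label{eq:optx}\\
v+\tau\varepsilon^2\{v+Dq(v)^Tu\}&=\varepsilon\ell_y.\label{eq:opty}
\end{align}
With $A^Tw$ held fixed, the left side of \eqref{eq:optx} is $(1+\tau)$-strongly monotone in $x$, by \eqref{eq:compensate}. With $u$ held fixed, the left side of \eqref{eq:opty} is $\frac12$-strongly monotone in $v$. Compare the solutions for two matrices, and use $|\tau|\le1+\tau$:
$$
|s-s'|\le\frac C{1+\tau}\,|A^Tw-A'^Tw'|,\qquad|w-w'|\le C(1+\tau)\varepsilon^2n\,|As-A's'|.
$$
By \eqref{eq:balance} this is a $C\varepsilon\sqrt n$-query, and $C\varepsilon\sqrt n\le c_0/\log m$ for small $c_2$. Its answer determines $x$ and $v$ through \eqref{eq:optx} and \eqref{eq:opty}. It therefore determines $y$ and the value of $g$.

For a gradient query, $s$ is constant and $|w-w'|\le Cn|As-A's|$. So \eqref{eq:balance} holds with $\delta_1$ arbitrarily small, and the answer again determines the value and the gradient. This proves (H1).

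(The marginal) Condition (H2) is immediate from \eqref{eq:smooth}. The marginal of $x$ is proportional to
$$
F_A(x)=e^{-|x|^2/2-\Lambda p(x)}\,\mathcal I\big(\gamma A\varrho(x)\big),
$$
with $\nu(t)=e^{-t}$. The pointwise bounds in (H3) follow from \eqref{eq:I}. Also
$$
\int_{|x|>2}F_A\le2e^{-\Lambda/2}(2\pi)^{m/2}\le e^{-m^2/4}.
$$

Finally, choose $m=\lfloor c\min\{\sqrt\kappa/\log\kappa,\sqrt d\}\rfloor$ with $c$ so small that $m+n\le d$ and $Cn\log^2m\le\kappa$. Proposition~\ref{prop:reduction} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:body}]
(Construction) Choose $m=\lfloor c\sqrt d\rfloor$ so that $b=d-m-n\ge13n$. The set \eqref{eq:body} is compact and convex. By Lemma~\ref{lem:phi}(2), it contains $\varepsilon\mathbb B$. Its points satisfy $|y|\le\varepsilon\sqrt{2b}$ and $|z|\le\varepsilon b$, so it lies in $2\mathbb B$. Its fiber over $x$ is $\varepsilon\mathcal C_{\gamma Ax}$, where
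$$
\mathcal C_u=\{(y,z):\varphi(u,y)+|z|\le b\}.
$$

(The support function is affine in $u$) Let $|u|\le u_0$. Since $\sqrt{2b}>5\sqrt n$, the set $\{y:\varphi(u,y)\le b\}$ is the ball of radius $\sqrt{2b}$. The support function of $\mathcal C_u$ at $\vartheta=(v,\zeta)$ is thus
$$
h_u(\vartheta)=\max_{|y|\le\sqrt{2b}}\big[v\cdot y+|\zeta|\{b-\varphi(u,y)\}\big].
$$
The bijection \eqref{eq:dual} fixes every point outside this ball, so it maps the ball onto itself. If $|v|<\sqrt{2b}\,|\zeta|$, the unconstrained maximizer is therefore feasible, and
$$
h_u(\vartheta)=b|\zeta|+\frac{|v|^2}{2|\zeta|}+|\zeta|\,u\cdot q(v/|\zeta|).
$$
Otherwise the maximum is attained on the boundary, and $h_u(\vartheta)=\sqrt{2b}\,|v|$. In both cases
$$
h_u(\vartheta)=h_0(\vartheta)+u\cdot\bar q(\vartheta),\qquad\bar q(v,\zeta)=|\zeta|\,q(v/|\zeta|),
$$
with $\bar q(v,0)=0$. By Lemma~\ref{lem:phi}(1), $\bar q$ is $Cn$-Lipschitz.

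(Queries) Consider the projection of a point $(x_0,\vartheta_0)$, where $\vartheta_0\in\R^{n+b}$. Put
$$
D(u)=\tfrac12\operatorname{dist}(\vartheta_0,\varepsilon\mathcal C_u)^2=\max_\vartheta\big\{\vartheta\cdot\vartheta_0-\tfrac12|\vartheta|^2-\varepsilon h_0(\vartheta)-\varepsilon u\cdot\bar q(\vartheta)\big\}.
$$
The objective is $1$-strongly concave. Adding the optimality inequalities for the maximizers $\vartheta,\vartheta'$ at $u,u'$ gives
$$
|\vartheta-\vartheta'|^2\le\varepsilon|u-u'|\,|\bar q(\vartheta)-\bar q(\vartheta')|,
$$
so $|\vartheta-\vartheta'|\le C\varepsilon n|u-u'|$. Hence, on $\{|u|<u_0\}$, the function $D$ is convex and differentiable, and $\nabla D(u)=-\varepsilon\bar q(\vartheta)$ is $C\varepsilon^2n^2$-Lipschitz.

The $x$-component of the projection minimizes $\frac12|x-x_0|^2+D(\gamma Ax)$ over $\mathbb B$. With $s=x$ and $w=\nabla D(\gamma As)$, this says that $s$ is the projection of $x_0-\gamma A^Tw$ onto $\mathbb B$. So \eqref{eq:balance} holds with $\delta_1=\gamma$ and $\delta_2=C\varepsilon^2n^2$. The resulting coupling is at most $C\varepsilon n\le C/d\le c_0/\log m$. The other components are the projection of $\vartheta_0$ onto $\varepsilon\mathcal C_{\gamma As}$, which the answer determines. This proves (H1).

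(The marginal) Condition (H2) is immediate. For $f=0$, integrating over $z\in\R^b$ and then over $y$ shows that the marginal of $x$ is proportional to
$$
\mathbf 1\{|x|\le1\}\,\mathcal I(\gamma Ax),\qquad\text{with }\nu(t)=(1-t/b)_+^b.
$$
For $f=|\theta|^2/2$, this is multiplied by a factor between $e^{-2}$ and $1$. In both cases \eqref{eq:I} gives (H3), because $2e^{1/2}<4$ and $e^{-3}/2>1/100$. Proposition~\ref{prop:reduction} completes the proof.
\end{proof}

\end{document}
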